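\documentclass[12pt]{amsart}
\usepackage{amssymb,amsfonts,latexsym}
\usepackage[margin=1.1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Rep}{Rep}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\CYB}{CYB}
\DeclareMathOperator{\Alt}{Alt}
\newcommand{\ot}{\otimes}
\newcommand{\one}{\mathbf{1}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\G}{\mathcal{G}}
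\newcommand{\OO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\Fp}{\overline{\mathbb{F}}_p}

\begin{document}

\title[Classical module categories]{Classical module categories over affine algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an affine algebraic group over an algebraically closed field of characteristic $0$. We classify the semisimple module categories of finite rank over $\Rep(G)$ which are classical, i.e., admit a dimension function. In particular, we classify all Hopf $2$-cocycles for $\OO(G)$. Each such category decomposes, uniquely up to conjugacy, into a module category over a subgroup $S$ whose identity component is a torus, and a nilpotent $S$-invariant solution of the classical Yang--Baxter equation. Along the way we show that a reductive group with a minimal Hopf $2$-cocycle has toral identity component, answering a question of Etingof and Gelaki, and we deduce the analogous statement for full multiplicity ergodic actions of compact groups on factors. The starting point is that over $\Fp$ every classical finite exact module category comes from a finite group subscheme.
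\end{abstract}

\maketitle

\section{introduction}

Let $G$ be an affine group scheme of finite type over an algebraically closed field $k$. For finite groups, twists were classified by Movshev \cite{Mov}, and exact module categories over $\Rep(G)$ by Ostrik \cite{O} and Etingof--Ostrik \cite{EO}. Gelaki \cite{G1} proved that for a finite group scheme as well, each indecomposable exact module category is the category $\Rep(H,\psi)$ of projective representations of a group subscheme $H$. For infinite $G$, \cite[Theorem 4.5]{G1} classifies the module categories of this form, which are called geometrical. These do not include the twists that produce a Weyl algebra or a generic quantum torus, and the problem of classifying the others, even the fiber functors over $\mathbb{C}$, was left open there.

Work on this problem has centered on Hopf $2$-cocycles for $\OO(G)$ over $\mathbb{C}$, i.e., on tensor structures on the forgetful functor. They have been classified for unipotent groups \cite{EG2}, for connected nilpotent groups \cite{G2}, and for groups whose identity component is a torus \cite{G3}; see also \cite{Oh} for $SL_3$. For connected solvable groups, those whose toral part is trivial or centrally supported are classified in \cite{G4}. The general solvable case and the reductive case are stated as open in \cite{G4} and \cite{G3}. A basic obstacle has been \cite[Question 7.2]{EG1}, which asks whether a reductive group with a minimal Hopf $2$-cocycle must have a torus as its identity component. This is proved in \cite{G3} for cocycles lying in a regular family through the trivial one.

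In this paper we settle the classification for every affine algebraic group in characteristic $0$, and in every finite rank. Call a module category \emph{classical} if it has a positive additive function $d$ with $d(X\ot M)=\dim(X)d(M)$. In rank $1$ these are the dimension preserving fiber functors. Our main result, Theorem \ref{main}, says that the indecomposable classical semisimple module categories of finite rank over $\Rep(G)$ are in bijection with the conjugacy classes of triples $(S,\Phi,r)$, where
\begin{itemize}
\item $S\subseteq G$ is a closed subgroup whose identity component is a torus,
\item $\Phi$ is a minimal module category of finite rank over $\Rep(S)$, and
\item $r\in(\wedge^2\Lie G)^S$ is a nilpotent solution of the classical Yang--Baxter equation.
\end{itemize}
The categories $\Phi$ are given by $2$-cochains on discrete groups (Proposition \ref{explicit}), and the geometrical case is that of finite $S$ and $r=0$. In rank $1$ the theorem is a Jordan decomposition $J=J(r)\beta$ of Hopf $2$-cocycles (Corollary \ref{cocycles}).

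The proof passes through positive characteristic. In Section \ref{charp} we show that over $\Fp$ every classical finite exact module category is geometrical (Theorem \ref{finite}). The reason is that the Frobenius twists of a faithful representation give infinitely many objects of bounded size in the dual category, all defined over one finite field, so two of them are isomorphic. This makes Gelaki's theorem on finite group schemes applicable. In Section \ref{red} we use it, by reduction modulo large primes, to answer \cite[Question 7.2]{EG1} affirmatively (Theorem \ref{torus}). Reduction modulo $p$ was applied earlier to Hopf actions, by a different argument, in \cite{CEW}.

For $G=GL_n$, Theorem \ref{torus} identifies the closed orbits in the variety of module structures. In Section \ref{deform} we compute the deformations of these, following the order by order method of Drinfeld \cite{Dr} and using the universal twist of Etingof and Kazhdan \cite{EK1,EK2}. In Section \ref{class} we obtain the classification; uniqueness rests on a variant of Luna's slice argument \cite{L}.

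Section \ref{appl} contains applications. One of them is that a compact group acting ergodically with full multiplicity on a factor has abelian identity component. This question is raised in \cite{NT}, where Wassermann's computations for $SU(2)\times SU(2)$ and $SU(3)$ are cited as the only evidence.

We do not classify module categories of infinite rank or nonclassical ones. In characteristic $0$ we assume semisimplicity, and in characteristic $p$ we treat only the field $\Fp$. Classicality is automatic when $G^0$ is solvable, but cannot be omitted in general (Remark \ref{sharp}).

\section{Preliminaries}

We work over an algebraically closed field $k$ of characteristic $p\ge 0$. Group schemes are affine and of finite type, and subgroups are closed but not necessarily reduced. Reductive groups may be disconnected. The symmetry of $\Rep(G)$ is denoted by $c$.

\subsection{Module categories}
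A module category $\M$ over $\Rep(G)$ is \emph{finite} if, as an abelian category, it is the category of finite dimensional modules over a finite dimensional algebra $A$. It is \emph{exact} if every additive module functor out of it is exact; semisimple categories are exact. Let $\E$ be the monoidal category of right exact endofunctors of $\M$, i.e., of $A$-bimodules. The action is an exact monoidal functor $F:\Rep(G)\to\E$, and we refer to the module category by $F$. Once the underlying categories are identified, an equivalence of module categories is a monoidal isomorphism of such functors.

If $\M$ is finite and semisimple, with simple objects indexed by $I$, then $|I|$ is its \emph{rank}, and $\E$ is the category of $I\times I$ matrices of vector spaces. We write $N_X$ for the matrix of dimensions of $F(X)$.

\begin{definition}
A finite module category $\M$ is \emph{classical} if there is a real valued function $d$ on its objects, additive on exact sequences and positive on nonzero objects, such that $d(X\ot M)=\dim(X)d(M)$ for all $X$ and $M$.
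\end{definition}

For semisimple $\M$ this implies that $\dim X$ is the spectral radius of $N_X$.

\begin{lemma}\label{descend}
Let $K\subseteq G$, and let $\M$ be an indecomposable finite semisimple module category over $\Rep(K)$. Then $\M$ is indecomposable over $\Rep(G)$. If it is classical over $\Rep(G)$, then it is classical over $\Rep(K)$.
\end{lemma}

\begin{proof}
Every $K$-module is a subquotient of a $G$-module, which gives the first claim. Let $V$ be a faithful $G$-module. The matrix $N_{V\oplus V^*}$ is symmetric and irreducible, and commutes with all $N_U$, $U\in\Rep(K)$. By the Perron--Frobenius theorem, $d(U\ot M)=\nu(U)d(M)$ for an additive and multiplicative function $\nu$. On nonzero objects $\nu$ is bounded below by a positive constant. The composition factors of $U^{\ot j}$ have dimension at most $\dim S^j(U\ot U^*)$, which is polynomial in $j$. Estimating $\nu(U)^j$ by the length of $U^{\ot j}$, we get $\nu(U)\ge\dim U$. Equality holds for $G$-modules, hence for their subquotients.
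\end{proof}

\subsection{The support}\label{supp}
Let $F$ be finite, exact and indecomposable. Its dual category $\D(F)$ consists of objects $E\in\E$ with natural isomorphisms $s_X:F(X)\ot E\to E\ot F(X)$, multiplicative in $X\in\Rep(G)$. It is a rigid tensor category with simple unit object. The symmetry gives a tensor functor
$$\widetilde F:\Rep(G)\to\D(F),\qquad Y\mapsto (F(Y),F(c_{-,Y})).$$

A faithful module $V$ generates $\Rep(G)$ under sums, tensor products, duals and subquotients. Therefore \emph{morphisms and subobjects in $\D(F)$ are detected by $s_V$}: they are the morphisms of $\E$ commuting with $s_V$, and the subobjects $E'$ with $s_V(F(V)\ot E')=E'\ot F(V)$.

\begin{definition}
$F$ is \emph{minimal} if $\widetilde F$ is fully faithful and its image is closed under subquotients.
\end{definition}

For a Hopf $2$-cocycle, $\D(F)$ is the category of finite dimensional modules over the twisted Hopf algebra, and minimality means that its $R$-form is nondegenerate, as in \cite{EG1}.

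Let $K,K'\subseteq G$, and let $F,F'$ be monoidal functors from $\Rep(K),\Rep(K')$ to $\E$. If $g\in G(k)$ and $gKg^{-1}=K'$, let ${}^gF$ be the transport of $F$ to $\Rep(K')$. We call an isomorphism $\alpha:F\circ\Res\to F'\circ\Res$ \emph{standard, with conjugator $g$}, if $\alpha_X=\phi_X\circ F(g_X)$ for a monoidal isomorphism $\phi:{}^gF\to F'$. Standard isomorphisms are closed under composition and inversion.

The next proposition is the analogue of \cite[Theorem 3.1]{G2} in arbitrary rank.

\begin{proposition}\label{support}
Let $F$ be an indecomposable finite exact module category over $\Rep(G)$.

1) There are a subgroup $K\subseteq G$ and a minimal module category $F_K$ over $\Rep(K)$ such that $F\cong F_K\circ\Res$.

2) If $F_K$ and $F_{K'}$ are minimal, then every monoidal isomorphism $F_K\circ\Res\to F_{K'}\circ\Res$ is standard.
\end{proposition}

\begin{proof}
1) Let $\mathcal{A}\subseteq\D(F)$ consist of the subquotients of the objects $\widetilde F(X)$. The isomorphisms $s$ make $\widetilde F:\Rep(G)\to\mathcal{A}$ a central functor, compatibly with the symmetry of $\Rep(G)$. By \cite[Proposition 1]{B}, an exact central functor from $\Rep(G)$ to a tensor category, all of whose objects are subquotients of objects in the image, is restriction to a subgroup $K$ followed by a tensor equivalence $\Psi$ (see also \cite[Proposition 6.5, Remark 6.6]{G1}). Let $F_K$ be the composition of $\Psi$ with the forgetful functor to $\E$. Then $\widetilde F_K$ and $\Psi$ agree on $G$-modules, hence on their subquotients. So $F_K$ is minimal.

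2) The isomorphism identifies the two categories $\mathcal{A}$. It thus gives a tensor equivalence $\Theta:\Rep(K)\to\Rep(K')$ and a monoidal isomorphism $\theta:\Theta\circ\Res\to\Res$. The functor $\Theta$ is symmetric, since it is so on $G$-modules. By \cite[Theorem 3.2]{DM}, it intertwines the forgetful functors. Then $\theta$ becomes a tensor automorphism of the forgetful functor of $\Rep(G)$, i.e., an element $g\in G(k)$, and $\Theta$ becomes transport by $g$.
\end{proof}

The subgroup $K$, which is unique up to conjugacy, is the \emph{support} of $F$. If $F$ factors through $\Rep(H)$, its support can be chosen inside $H$.

\subsection{The general linear group}\label{gl}
Let $\dim V=n$, and assume that $p=0$ or $p>n+1$. Let $\mathcal{T}$ be the category of tilting modules over $GL(V)$; for $p=0$ it is all of $\Rep(GL(V))$. Let $\E$ be any $k$-linear Karoubian monoidal category. A \emph{symmetry} in $\E$ is an object $W$ with an involution $R\in\End(W\ot W)$ satisfying the braid relation, such that the antisymmetrizer $a_{n+1}$ is zero on $W^{\ot(n+1)}$ and the image $D$ of $a_n$ on $W^{\ot n}$ is invertible.

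\begin{lemma}\label{present}
The assignment $F\mapsto(F(V),F(c_{V,V}))$ is an equivalence from the groupoid of $k$-linear monoidal functors $\mathcal{T}\to\E$ to the groupoid of symmetries in $\E$.
\end{lemma}

\begin{proof}
By \cite{DP}, $\End_{GL(V)}(V^{\ot m})$ is the quotient of $k[\mathfrak{S}_m]$ by the ideal generated by $a_{n+1}$ (the zero ideal if $m\le n$). So pairs $(W,R)$, without the condition on $D$, are the same as monoidal functors on the category $\mathcal{P}$ of summands of sums of the $V^{\ot m}$. The exterior powers of $V$ lie in $\mathcal{P}$, so every tilting module has the form $X\ot\det^{-j}$ with $X\in\mathcal{P}$. Tensoring with $\det$ is fully faithful, and $c_{\det,\det}=1$. Hence a functor with $D$ invertible extends by $F(X\ot\det^{-j})=F(X)\ot D^{-j}$, with tensor structure given by the maps $F(c_{\det,X})$. Monoidal isomorphisms extend uniquely to duals, hence from $\mathcal{P}$ to $\mathcal{T}$.
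\end{proof}

The Grothendieck ring of $\mathcal{T}$ equals that of $\Rep(GL(V))$, and is generated by the $\wedge^iV$ and $\det^{-1}$. Thus for matrix categories $\E$, the ranks of the idempotents $a_i$ on the matrix entries determine all the $N_X$, and so determine whether $F$ is indecomposable or classical.

We use the following facts for $p=0$ \cite{K}. If a reductive group acts linearly on a vector space, the closure of each orbit contains a unique closed orbit. This orbit is reached as a limit along a cocharacter, and it has reductive stabilizers.

\subsection{Nilpotent $r$-matrices}\label{rmat}
Let $p=0$ and $\g=\Lie G$. An \emph{$r$-matrix} is an element $r\in\wedge^2\g$ with
$$\CYB(r):=[r^{12},r^{13}]+[r^{12},r^{23}]+[r^{13},r^{23}]=0.$$
The span $\mathfrak{k}_r$ of its tensor factors is a Lie subalgebra, on which $r^{-1}$ is a nondegenerate $2$-cocycle \cite{Dr}. We call $r$ \emph{nilpotent} if it acts nilpotently on $V\ot V$ for a faithful $G$-module $V$.

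A cocharacter of $GL(V)$ grades every $GL(V)$-module. The \emph{order} of a vector is the lowest degree occurring in it; the order of $0$ is $\infty$.

\begin{lemma}\label{nilp}
Let $S\subseteq GL(V)$ be reductive, with centralizer $Z$. An $S$-invariant $r$-matrix in $\mathfrak{gl}(V)$ is nilpotent if and only if it has positive order for some cocharacter of $Z$.
\end{lemma}

\begin{proof}
The condition is clearly sufficient. For the converse it is enough to show that a nilpotent $r$ with closed $Z$-orbit is zero. The radical filtration of the $\mathfrak{k}_r$-module $V$ is $S$-stable, so it is split by a cocharacter of $Z$. The limit $r_0$ of $r$ along this cocharacter is conjugate to $r$. The algebra $\mathfrak{k}_{r_0}$ lies in the image of $\mathfrak{k}_r$ in $\End(\mathrm{gr}V)$, and equals it by dimension. So $\mathfrak{k}_{r_0}$, and hence $\mathfrak{k}_r$, acts semisimply on $V$.

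Write $\mathfrak{k}_r=\mathfrak{z}\oplus\mathfrak{s}$, with $\mathfrak{z}$ central and $\mathfrak{s}$ semisimple. The summands are orthogonal for $r^{-1}$. By Whitehead's lemma, $r^{-1}$ has the form $(x,[\,\cdot\,,\,\cdot\,])$ on $\mathfrak{s}$, for some $x\in\mathfrak{s}$. The centralizer of $x$ lies in the kernel of this form, so $\mathfrak{s}=0$. Thus $r$ is diagonalizable and nilpotent, and $r=0$.
\end{proof}

It follows that nilpotency does not depend on $V$.

Put $\partial(J):=J^{12,3}J^{1,2}-J^{1,23}J^{2,3}$, so that an invertible $J$ is a twist when $\partial(J)=0$. The universal formulas of Etingof and Kazhdan (\cite{EK1,EK2}; see also \cite[Section 5]{EG1}) provide a series
$$J(r)=1+\tfrac12r+J_2(r)+J_3(r)+\cdots$$
in $U(\g)^{\ot2}$ with the following properties.
\begin{enumerate}
\item[(a)] $J_j(r)$ is a linear combination, with universal coefficients, of the elements obtained by distributing the $2j$ tensor factors of $r^{\ot j}$ into two nonempty ordered products.
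\item[(b)] The identity $\partial(J(r))=0$ is a formal consequence of $\CYB(r)=0$, valid over any commutative $k$-algebra. That is, the homogeneous components of $\partial(J(r))$, as polynomials in $r\in\wedge^2\g$, have coefficients in the ideal generated by the coordinates of $\CYB(r)$.
\end{enumerate}
Let $\Alt$ be the antisymmetrizing projector. The linear term of $\partial(J(r))$ vanishes. Its quadratic term $\partial_2(r)$ differs from $\frac14(r^{13}r^{12}-[r^{12},r^{23}]-r^{13}r^{23})$ by the coboundary of $\pm J_2(r)$, which $\Alt$ kills. Hence
\begin{equation}\label{alt}
\Alt\partial_2(r)=-\tfrac16\CYB(r).
\end{equation}

If $r$ has positive order for a cocharacter, then $J_j(r)$ has order at least $j$. So for a nilpotent $r$-matrix, the series $J(r)$ terminates on each tensor product of $G$-modules, and defines a twist on $\Rep(G)$.

\section{module categories over $\Fp$}\label{charp}

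\subsection{Finiteness of the support}
Let $L$ be a finite group scheme. For a $2$-cocycle $\psi:H\times H\to\mathbb{G}_m$ on a subgroup $H$, let $\Rep(H,\psi)$ be the category of weight $1$ representations of the corresponding central extension of $H$ by $\mathbb{G}_m$. By \cite[Theorem 6.1]{G1}, $(H,\psi)\mapsto\Rep(H,\psi)$ is a bijection from conjugacy classes of pairs, with $\psi$ taken up to coboundaries, to indecomposable exact module categories over $\Rep(L)$. The category $\Rep(L,\psi)$ is classical. It is also minimal over $\Rep(L)$, since otherwise the same theorem, applied to its support, would realize it by a smaller subgroup.

\begin{theorem}\label{finite}
Let $k=\Fp$. Every indecomposable classical finite exact module category over $\Rep(G)$ is equivalent to $\Rep(L,\psi)$ for a finite group subscheme $L\subseteq G$. The pair $(L,\psi)$ is unique up to conjugacy, and $L$ is the support.
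\end{theorem}

\begin{proof}
By the above and Proposition \ref{support}, it suffices to show that the support $K$ is finite. Let $V$ be a faithful $G$-module. The algebra $A$, the bimodule $W=F(V)$ and the map $R=F(c_{V,V})$ are defined over some finite field $\mathbb{F}_q$.

The $a$-th Frobenius twist $V^{(a)}$ is the image of the natural map from the invariants to the coinvariants of $\mathfrak{S}_{p^a}$ in $V^{\ot p^a}$. Since $F$ is exact, $F(V^{(a)})$ is obtained in the same way from $W^{\ot p^a}$, with the symmetric group acting through $R$. Its isomorphism $s_V$ is induced by a product of copies of $R$. So the pairs $(F(V^{(a)}),s_V)$ are all defined over $\mathbb{F}_q$.

As a left $A$-module, $F(V^{(a)})$ is the object $V^{(a)}\ot A$ of $\M$, on which $d$ takes the value $\dim(V)d(A)$. Its dimension is therefore bounded independently of $a$. There are only finitely many such pairs over $\mathbb{F}_q$, so $\widetilde F(V^{(a)})\cong\widetilde F(V^{(b)})$ in $\D(F)$ for some $a<b$.

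By minimality, $V^{(a)}\cong V^{(b)}$ as $K$-modules. The kernels of these modules are the $a$-th and $b$-th Frobenius kernels of $K$. Thus the maximal ideal $\m$ of the local ring of $K$ at $1$ satisfies $\m^{[p^a]}=\m^{[p^b]}\subseteq\m\cdot\m^{[p^a]}$. By Nakayama's lemma $\m^{[p^a]}=0$, so $K$ is finite.
\end{proof}

\subsection{Finite group schemes with few projective representations}
By Jordan's theorem, each finite subgroup of $GL_n(\mathbb{C})$ has an abelian subgroup of index at most some number $\mathsf{j}(n)$. By lifting representations, the same holds in characteristic $p$ for subgroups of order prime to $p$.

\begin{proposition}\label{bounded}
Given $n$ and $m$, the following holds for all large $p$. Let $L\subset GL(V)$, $\dim V=n$, be a finite group scheme acting semisimply on $V$. Suppose that $\Rep(L,\psi)$ is semisimple of rank $m$ for some $\psi$. Then every simple $L$-module has dimension at most $n!\,\mathsf{j}(n)^2$.
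\end{proposition}

\begin{proof}
Let $\widehat L$ be the central extension defined by $\psi$, and let $A=k_\psi[L]$ be the twisted group algebra. It is semisimple, with center of dimension $m$. Put $\mathfrak{l}=\Lie L$.

\emph{Step 1: $V$ is a semisimple $\mathfrak{l}$-module.} Let $\mathfrak{n}$ be the radical of the associative subalgebra of $\End(V)$ generated by $\mathfrak{l}$. For $p>n$ it is the kernel of the trace form, so it is $L$-stable. Thus $\mathfrak{n}V$ has an $L$-stable complement, which is killed by $\mathfrak{n}$. Hence $\mathfrak{n}V=\mathfrak{n}^2V$, and $\mathfrak{n}=0$.

\emph{Step 2: $L^0$ is diagonalizable.} Put $\mathfrak{s}=[\mathfrak{l},\mathfrak{l}]$. In characteristic $0$, the derived algebra of a subalgebra of $\mathfrak{gl}_n$ acting semisimply is perfect, has nondegenerate Killing form, and has $H^2=0$. For fixed $n$ this is a first order statement about the field, so it holds for large $p$. The derived algebra $\mathfrak{s}'$ of the preimage of $\mathfrak{s}$ in $\Lie\widehat L$ is therefore an $L$-stable copy of $\mathfrak{s}$.

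The Casimir element of $\mathfrak{s}'$ gives an $L$-invariant, hence central, element $\Omega\in A$. The twisted group algebra of the first Frobenius kernel is a subalgebra of $A$. It has a PBW basis of monomials, with exponents less than $p$, in lifts of a basis of $\mathfrak{l}$. So if $\mathfrak{s}\ne0$ and $p>2m$, the elements $1,\Omega,\dots,\Omega^m$ are linearly independent, which is impossible.

Thus $\mathfrak{l}$ is abelian, and by Step 1 it contains no nonzero nilpotent matrix. So $L^0$ has no subgroup $\alpha_p$, and is diagonalizable by \cite[IV, \S3, 3.7]{DG}.

\emph{Step 3: the \'etale part.} We have $L=L^0\rtimes L(k)$. The group $L(k)$ permutes the weights of $L^0$ on $V$, so the centralizer $\Gamma'$ of $L^0$ in $L(k)$ has index at most $n!$. The commutator in $\widehat L$ gives a homomorphism from $\Gamma'$ to the character group of $L^0$, which is an abelian $p$-group. Let $\Gamma''$ be its kernel.

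Suppose that $\Gamma''$ has a subgroup $Q$ of order $p$, and put $A_1=k_\psi[L^0\times Q]$. The algebra $A$ is free over $A_1$, and contains $A_1$ as a bimodule direct summand. So each $A_1$-module $X$ is a summand of the projective module $A\ot_{A_1}X$, and $A_1$ is semisimple. But a suitable lift of a generator of $Q$ is a central element $x\ne1$ of $A_1$ with $(x-1)^p=0$. This contradiction shows that $p\nmid|\Gamma''|$.

By Jordan's theorem and \cite[Theorem 1.41]{I}, $\Gamma''$ has a characteristic abelian subgroup $N$ of index at most $\mathsf{j}(n)^2$. Now let $Q$ be a Sylow $p$-subgroup of $\Gamma'$. It is abelian, and $\Gamma'=\Gamma''Q$. It permutes the weight spaces of $N$ in $V$, and does so trivially because $p>n$. So $Q$ centralizes $N$.

Therefore $L^0NQ$ is a commutative subgroup of $L$ of index at most $n!\,\mathsf{j}(n)^2$. Each simple $L$-module is a quotient of a module induced from a character of this subgroup, and the bound follows.
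\end{proof}

\section{reductive supports}\label{red}

We first extend functors from tilting modules to all modules. The use of Steinberg modules for this purpose comes from the theory of abelian envelopes \cite{C}.

\begin{lemma}\label{extend}
Let $p>n+1$, and let $\M$ be a finite semisimple category. Let $F:\mathcal{T}\to\E$ be a $k$-linear monoidal functor, and suppose that a positive additive function $d$ satisfies $d(T\ot M)=\dim(T)d(M)$ for all $T\in\mathcal{T}$. Then $F$ extends to a classical module category over $\Rep(GL(V))$.
\end{lemma}

\begin{proof}
Tilting modules have no higher extensions between them, and they generate the derived category \cite[II.E]{J}. So $K^b(\mathcal{T})\to D^b(\Rep(GL(V)))$ is a monoidal equivalence, and $F$ induces a triangulated monoidal functor $D^b(\Rep(GL(V)))\to K^b(\E)$.

Let $X$ be a module, and let $St$ be the Steinberg module of highest weight $(p^a-1)\rho$. For large $a$, Kempf's vanishing theorem shows that $St\ot X$ and its dual have good filtrations, so $St\ot X$ is tilting. Hence $F(St)\ot H^i(F(X))=0$ for $i\ne0$. The functor $F(St)$ multiplies $d$ by $\dim St$, so it kills no nonzero object. Thus $H^i(F(X))=0$ for $i\ne0$, and $H^0\circ F$ is exact and monoidal. It is classical because tilting modules span the Grothendieck group.
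\end{proof}

\begin{theorem}\label{torus}
Let $p=0$, and let $K$ be reductive. If $\Rep(K)$ has an indecomposable classical finite semisimple module category which is minimal, then $K^0$ is a torus.
\end{theorem}

\begin{proof}
Let $F$ be such a category, of rank $m$, and embed $K$ in $GL(V)$, $\dim V=n$. Suppose that $K^0$ is not a torus. Then $K$ has a simple module $U$ of dimension greater than $n!\,\mathsf{j}(n)^2$. After tensoring with a power of $\det$, we may assume that $U\subseteq V^{\ot a}$ for some $a$.

By minimality, the symmetry $(W,R)$ of $F$ has the following properties.
\begin{enumerate}
\item[(i)] $W$ is a direct sum of subobjects which are simple with respect to $s_V$.
\item[(ii)] $W^{\ot a}$ has a subobject which is simple with respect to $s_V$ and has dimension matrix $N_U$.
\end{enumerate}
Here ``simple'' means stable under $s_V$ in the sense of Section \ref{supp}, with no proper nonzero stable subobject. Note that $s_V$ is a product of copies of $R$.

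Fix the dimension matrices of $W$ and of the images of the $a_i$. The existence of a symmetry with these matrices, satisfying (i) and (ii), is a first order statement about the field. So it holds over $\Fp$ for all large $p$. By Lemmas \ref{present} and \ref{extend}, we obtain an indecomposable classical semisimple module category of rank $m$ over $\Rep(GL_n)$ over $\Fp$. By Theorem \ref{finite}, it is $\Rep(L,\psi)$, where the finite group scheme $L$ is its support.

Since $\Rep(L,\psi)$ is minimal, (i) says that $L$ acts semisimply on the standard module, and (ii) provides a simple $L$-module $\overline U$ with $N_{\overline U}=N_U$. Taking spectral radii, we get $\dim\overline U=\dim U$. This contradicts Proposition \ref{bounded}.
\end{proof}

\section{deformations of toral module categories}\label{deform}

From now on $p=0$, and \emph{all module categories are finite, semisimple and indecomposable}.

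\subsection{Triples}

\begin{definition}
A \emph{toral pair} $(S,\Phi)$ for $G$ consists of a subgroup $S$ such that $S^0$ is a torus, and a minimal classical module category $\Phi$ over $\Rep(S)$. A \emph{triple} $\tau=(S,\Phi,r)$ consists of a toral pair and a nilpotent $r$-matrix $r\in(\wedge^2\g)^S$. Two triples are \emph{conjugate} if there is $g\in G$ such that $gSg^{-1}=S'$, $gr=r'$, and ${}^g\Phi$ is equivalent to $\Phi'$.
\end{definition}

The twist $J(r)$ commutes with $S$, so it is a tensor structure on $\Res:\Rep(G)\to\Rep(S)$. Let $F_\tau$ be the composition of this tensor functor with $\Phi$. It is a classical module category over $\Rep(G)$.

A standard isomorphism $\Phi\circ\Res\to\Phi'\circ\Res$ with conjugator $g$ takes $\Phi(f)$ to $\Phi'(gfg^{-1})$, for every $S$-linear endomorphism $f$ of a $G$-module. It is therefore also a monoidal isomorphism $F_{(S,\Phi,r)}\to F_{(S',\Phi',gr)}$. In particular, conjugate triples give equivalent module categories.

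Let $K_\tau$ be the smallest subgroup which contains $S$ and whose Lie algebra contains $\mathfrak{k}_r$. Then $\tau$ is a triple for $K_\tau$, so $F_\tau$ factors through $\Rep(K_\tau)$.

In the rest of this section $G=GL(V)$ and $(S,\Phi)$ is a toral pair. We identify $\Phi(X)\ot\Phi(Y)$ with $\Phi(X\ot Y)$.

\subsection{Cohomology}
Let $B$ be the rational $S$-module with $\Hom_S(Y,B)=\Hom_\E(\Phi(Y),\one)$. It is an algebra, and has finite multiplicities. By rigidity,
\begin{equation}\label{kleisli}
\Hom_\E(\Phi(Y),\Phi(Y'))=\Hom_S(Y,Y'\ot B).
\end{equation}
Let $\epsilon:\Phi(B)\to\one$ be the counit, and let $\sigma_X:B\ot X\to X\ot B$ correspond to $\epsilon\ot1_{\Phi(X)}$. Under (\ref{kleisli}), tensoring $f$ with $1_{\Phi(X)}$ on the left gives $1_X\ot f$, while tensoring on the right gives $(1\ot\sigma_X)(f\ot1_X)$.

The maps $\sigma_X$ are natural and multiplicative in $X$, and compatible with the product of $B$. Hence $\sigma_X(b\ot x)=x_{(0)}\ot x_{(1)}\cdot b$ for an action of $\OO(S)$ on $B$. This action makes $B$ a module algebra, and is equivariant for the conjugation action of $S$ on $\OO(S)$. Let $\m\subset\OO(S)$ be the augmentation ideal.

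\begin{lemma}\label{split}
We have $B=k\oplus B'$ as equivariant $\OO(S)$-modules, where $B'$ is a direct sum of submodules on each of which some element of $\m$ acts invertibly.
\end{lemma}

\begin{proof}
A morphism $\Phi(Y)\to\one$ lies in $\D(\Phi)$ exactly when the image of the corresponding map $Y\to B$ is killed by $\m$. By minimality, the annihilator of $\m$ in $B$ is thus $k=k\cdot 1$.

Decompose $B$ according to the connected components of $S$. The summands not supported on $T=S^0$ go into $B'$. The remaining summand is an $\OO(T)$-module algebra. Its $T$-weight spaces are finite dimensional, and $\OO(T)$ preserves them because $T$ is commutative. So this summand is the direct sum of generalized eigenspaces $B_t$, $t\in T$, and it remains to show that $B_1=k$.

Each nonzero weight space of $B_1$ contains a nonzero vector killed by $\m$. So $B_1$ has weight zero, and is a finite dimensional algebra. The characters of $T$, being grouplike in $\OO(T)$, act on it by automorphisms. If $B_1\ne k$, choose $b\in B_1\setminus k$ with $\m b\subseteq k$. Some character then sends $b$ to $b+z$ with $z\in k^\times$. The finite spectrum of $b$ would be invariant under translation by $z$, which is impossible in characteristic $0$.
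\end{proof}

Let $C^\bullet$ be the Davydov--Yetter complex \cite{Da,Y} of $\Phi\circ\Res$. Thus $C^j$ is the algebra of natural endomorphisms of $\Phi(X_1\ot\cdots\ot X_j)$, $X_i\in\Rep(G)$, and the differential $\delta$ is the alternating sum of the coface maps. For instance, $\delta\eta=\eta^{2,3}-\eta^{12,3}+\eta^{1,23}-\eta^{1,2}$. Let $C_0^\bullet$ be the subcomplex of the elements $\Phi(f)$, where $f$ is a natural $S$-linear endomorphism. It contains $(U(\g)^{\ot j})^S$, and we omit $\Phi$ from the notation for its elements.

\begin{proposition}\label{cohom}
The complex $C_0^\bullet$ is a direct summand of $C^\bullet$ with acyclic complement. The inclusion of $(\wedge^j\g)^S$ induces an isomorphism $(\wedge^j\g)^S\cong H^j(C^\bullet)$, and $\Alt$ kills the coboundaries of $C_0^\bullet$.
\end{proposition}

\begin{proof}
By (\ref{kleisli}), $C^j=\Hom_S(\OO(G)^{\ot j},B)$, where $S$ acts by conjugation. By the formulas following (\ref{kleisli}), the first coface map is given by the counit of $\OO(G)$, the last by its action on $B$, and the others by its multiplication. So $C^\bullet$ is the invariant part of the bar complex computing $\Ext_{\OO(G)}(k,B)$. Averaging over the reductive group $S$ shows that this part is a direct summand.

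The summand $k$ of $B$ gives $C_0^\bullet$. By Lemma \ref{split}, $\Ext_{\OO(G)}(k,B')=0$; here $\Ext$ commutes with direct sums since $\OO(G)$ is Noetherian. The remaining claims are the Hochschild--Kostant--Rosenberg description of $\Ext_{\OO(G)}(k,k)=\wedge^\bullet\g$.
\end{proof}

\subsection{Normal form}
Let $\lambda$ be a cocharacter of the centralizer of $S$. It grades the objects $\Phi(X)$. So each element of $C^j$ is a sum of homogeneous components, finite on each object, and $\delta$ preserves degrees. A gauge transformation by an invertible $x\in C^1$ sends a twist $J\in C^2$ to $x^{12}J(x^1x^2)^{-1}$.

\begin{proposition}\label{normal}
Let $J\in C^2$ be a twist such that $J-1$ has positive order. Then $J$ is gauge equivalent to $J(r)$, for an $S$-invariant $r$-matrix $r$ of positive order.
\end{proposition}

\begin{proof}
Suppose we have $r\in(\wedge^2\g)^S$ of positive order such that $J-J(r)$ and $\CYB(r)$ have order at least $m$. For $m=1$ we can take $r=0$. Substituting $\lambda(t)r$ for $r$ in property (b) of Section \ref{rmat}, we see that the part of $\partial(J(r))$ which is homogeneous of degree $j$ in $r$ has order at least $m+j-2$.

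Let $\eta$ and $\theta$ be the degree $m$ components of $J-J(r)$ and $\partial_2(r)$. The degree $m$ component of the equation $\partial(J)=0$ reads $\theta=\delta\eta$. Since $\theta\in C_0^3$, Proposition \ref{cohom} shows that $\theta$ is a coboundary in $C_0^\bullet$, so $\Alt\theta=0$. By (\ref{alt}), $\CYB(r)$ has order at least $m+1$. Then (b) gives $\theta=0$, and $\eta$ is a cocycle.

Write $\eta=\frac12\rho+\delta x$, where $\rho\in(\wedge^2\g)^S$ and $x\in C^1$ have degree $m$. Replace $r$ by $r+\rho$, and apply the gauge transformation $1+x$ to $J$. Now $J-J(r)$ and $\CYB(r)$ have order at least $m+1$.

As $m$ grows, $r$ stabilizes, since $\wedge^2\g$ is finite dimensional. The product of the gauge transformations stabilizes on each object. In the limit, $\CYB(r)=0$ and $J=J(r)$.
\end{proof}

\subsection{Invariant vectors}
Call a subgroup of $GL(V)$ a \emph{stabilizer} if it is the stabilizer of a vector in some $GL(V)$-module. Reductive subgroups are stabilizers, since their coset spaces are affine.

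\begin{proposition}\label{vectors}
Let $\tau=(S,\Phi,r)$ be a triple for $GL(V)$. If the support of $F_\tau$ is a stabilizer, then $F_\tau$ is minimal over $\Rep(K_\tau)$.
\end{proposition}

\begin{proof}
We first show that for each $GL(V)$-module $U$, every morphism $\one\to\widetilde F_\tau(U)$ in $\D(F_\tau)$ comes from a vector in $U^{K_\tau}$.

By Lemma \ref{nilp}, choose $\lambda$ centralizing $S$ for which $r$ has positive order. Put $\mathcal{R}=J(r)_{21}^{-1}J(r)=1+r+\cdots$. By (\ref{kleisli}), our morphism is an element $v\in(U\ot B)^S$ such that
$$(c_{X,U}\mathcal{R}\ot1_B)(x\ot v)=(1_U\ot\sigma_X)(v\ot x)$$
for all $x\in X$ and all $X$. This equation holds separately for the components $v_0\in U^S$ and $v'\in(U\ot B')^S$ of $v$. Grade $U$ and $X$ by $\lambda$, and put $B$ in degree $0$. The lowest component of $v'$ satisfies the equation with $\mathcal{R}$ replaced by $1$, so it is killed by $\m$. By Lemma \ref{split}, $v'=0$.

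We are left with $\mathcal{R}(x\ot v_0)=x\ot v_0$ for $x\in V$. Write $r=\sum y_i\ot z_i$, and put $\rho=\sum y_i\ot z_iv_0\in\g\ot U$. By property (a), in each higher term of $\mathcal{R}$ the first operator applied to $v_0$ is a tensor factor of one of the copies of $r$. The contribution of this term to $\End(V)\ot U$ is thus obtained, by an equivariant multilinear operation, from $\rho$ and at least one more copy of $r$. If $\rho\ne0$, all these contributions have greater order than $\rho$, and cannot cancel it. So $\rho=0$, and $v_0\in U^{K_\tau}$.

Now choose the support $K$ inside $K_\tau$. By minimality, the space of these morphisms is $U^K$. Hence $U^K=U^{K_\tau}$ for all $U$. Since $K$ is a stabilizer, $K=K_\tau$.
\end{proof}

\section{the classification}\label{class}

\subsection{Existence for $GL(V)$}
Fix a matrix category $\E$ and an object $W\in\E$. The group $\G=\Aut(W)$ is a product of general linear groups. The symmetries on $W$ form a closed $\G$-stable subset of $\End(W\ot W)$, because the condition on $D$ only concerns the traces of the idempotent $a_n$ on the matrix entries. These traces, and those of the other $a_i$, are constant on the closure of each orbit. By Lemma \ref{present}, the orbits are the isomorphism classes of monoidal functors with $F(V)\cong W$. We write $R(\tau)$ for the symmetry of $F_\tau$.

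\begin{proposition}\label{exist}
Each classical module category $F$ over $\Rep(GL(V))$ is isomorphic to $F_\tau$ for a triple $\tau=(S,\Phi,r)$ such that $R(S,\Phi,0)$ has a closed orbit.
\end{proposition}

\begin{proof}
Let $(W,R)$ be the symmetry of $F$. Choose a cocharacter $\lambda$ of $\G$ such that $R_0=\lim_{t\to0}\lambda(t)R$ has a closed orbit. The corresponding functor $F_0$ is indecomposable and classical. Write $F_0=\Phi\circ\Res$, with $\Phi$ minimal over the support $S$.

\emph{Step 1: $(S,\Phi)$ is a toral pair.} The socle filtration of the $S$-module $V$ induces a filtration of $W$, which we split by a cocharacter of $\G$. The limit of $R_0$ along it is the symmetry of the $S$-module $\mathrm{gr}V$. So its functor factors through the representations of the image of $S$ in $GL(\mathrm{gr}V)$, which is the quotient of $S$ by its unipotent radical. This limit is conjugate to $R_0$, so its support has dimension $\dim S$. Hence $S$ is reductive. By Lemma \ref{descend} and Theorem \ref{torus}, $(S,\Phi)$ is a toral pair.

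\emph{Step 2: $F$ is a twist of $F_0$.} Let $\E^+$ be the category of $\mathbb{Z}$-graded objects of $\E$, whose morphisms are the sums of homogeneous morphisms of nonnegative degree. It is monoidal and Karoubian. With the grading given by $\lambda$, the pair $(W,R)$ is a symmetry in $\E^+$, so Lemma \ref{present} gives a monoidal functor $F^+$ to $\E^+$. Forgetting the grading gives $F$, and keeping only the degree $0$ parts of morphisms gives $F_0$. Since $\Rep(GL(V))$ is semisimple, we can identify $F^+$ and $F_0$ as additive functors, by the identity maps on simple objects. The two tensor structures then differ by a twist $J\in C^2$ such that $J-1$ has positive order.

\emph{Step 3: the grading comes from $GL(V)$.} The cocharacter $\lambda$ takes values in the stabilizer $\Gamma$ of $R_0$, which is the group of monoidal automorphisms of $F_0$. By Lemma \ref{present}, applied over the dual numbers, $\Lie\Gamma$ is the space of $1$-cocycles in $C^\bullet$. By Proposition \ref{cohom}, this is $\g^S+\delta C^0$, where $C^0=\End(\one)=k^I$.

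Let $Z$ be the centralizer of $S$ in $GL(V)$. It follows that the natural homomorphism $Z\times(k^\times)^I\to\Gamma^0$ is surjective, so a positive multiple of $\lambda$ lifts along it. The factor $(k^\times)^I$ acts by scalars on the matrix entries of each $F_0(X)$, hence trivially on $C^\bullet$. We may therefore assume that the grading of $C^\bullet$ comes from a cocharacter of $Z$. Proposition \ref{normal} now gives $F\cong F_{(S,\Phi,r)}$, with $r$ nilpotent.
\end{proof}

\begin{corollary}\label{closed}
For every toral pair $(S,\Phi)$ for $GL(V)$, the orbit of $R(S,\Phi,0)$ is closed.
\end{corollary}

\begin{proof}
Write $\Phi\circ\Res\cong F_{\tau'}$, with $\tau'=(S',\Phi',r')$ as in Proposition \ref{exist}. The support $S$ is a stabilizer, so $K_{\tau'}$ is conjugate to $S$ by Proposition \ref{vectors}. Hence $r'$ is diagonalizable as well as nilpotent, and $r'=0$.
\end{proof}

\subsection{Isomorphisms for $GL(V)$}

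\begin{proposition}\label{unique}
Let $\tau=(S,\Phi,r)$ and $\tau'=(S',\Phi',r')$ be triples for $GL(V)$. Every monoidal isomorphism $\alpha:F_\tau\to F_{\tau'}$ is a standard isomorphism $\Phi\circ\Res\to\Phi'\circ\Res$, with a conjugator $g$ such that $gr=r'$.
\end{proposition}

\begin{proof}
By Lemma \ref{nilp}, the closure of the orbit of $R(\tau)$ contains $R_0=R(S,\Phi,0)$, and similarly for $\tau'$. By Corollary \ref{closed} and the uniqueness of the closed orbit, $\Phi\circ\Res\cong\Phi'\circ\Res$. Such an isomorphism is standard by Proposition \ref{support}. Composing $\alpha$ with its inverse, we may assume that $(S',\Phi')=(S,\Phi)$.

The stabilizer $\Gamma\subseteq\G$ of $R_0$ is reductive. Its elements are standard automorphisms of $\Phi\circ\Res$, so they act on $(\wedge^2\g)^S\subset C^2$ through their conjugators. Let $\mathcal{Y}\subseteq(\wedge^2\g)^S$ be the closed cone of nilpotent $r$-matrices. By Lemma \ref{nilp}, $k[\mathcal{Y}]^\Gamma=k$. So $k[\mathcal{Y}]$ has finite multiplicities as a $\Gamma$-module, and each isotypic component lies in finitely many degrees.

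In particular, the equivariant series $r\mapsto R(S,\Phi,r)$ has only finitely many terms on $\mathcal{Y}$. We obtain a $\G$-equivariant morphism of affine varieties
$$\mu:\mathcal{Z}:=\G\times_\Gamma\mathcal{Y}\to\End(W\ot W),\qquad[a,r]\mapsto a\cdot R(S,\Phi,r).$$
We claim that $\mu$ is a closed immersion.

It maps the zero section $\G/\Gamma$ isomorphically onto a closed orbit. A tangent vector at $[1,0]$ is represented by a pair $(\xi,\rho)\in\Lie\G\oplus(\wedge^2\g)^S$. Suppose that $d\mu$ kills it. Then over $k[t]/(t^2)$, the symmetry of the twist $1+\frac t2\rho$ is conjugate to $R_0$ by $1+t\xi$. By Lemma \ref{present}, $\rho$ is a coboundary. So $\rho=0$ by Proposition \ref{cohom}, and $\xi\in\Lie\Gamma$. Thus $d\mu$ is injective along the zero section, and $\mu$ is a closed immersion on each of its infinitesimal neighborhoods.

Equivalently, the image of $\mu^*$ surjects onto $k[\mathcal{Z}]/k[\mathcal{Z}]_{\ge j}$ for every $j$, where the grading comes from $\mathcal{Y}$. By Frobenius reciprocity, each $\G$-isotypic component of $k[\mathcal{Z}]$ lies in finitely many degrees. Therefore $\mu^*$ is surjective, which proves the claim.

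Now $\mu[\alpha_V,r]=\mu[1,r']$, so $\alpha_V\in\Gamma$ and $\alpha_V\cdot r=r'$. The standard automorphism given by $\alpha_V$ is a monoidal isomorphism $F_\tau\to F_{\tau'}$. It agrees with $\alpha$ on $V$, hence everywhere.
\end{proof}

\subsection{Arbitrary groups}
Every algebraic group $G$ embeds in some $GL(V)$ as a stabilizer. Indeed, by Chevalley's theorem we can realize $G\subseteq GL(V_0)$ as the stabilizer of a line $kv_0$ in a module, on which it acts by a character $\chi$. Put $V=V_0\oplus\chi^{-1}$. The group $GL(V_0)\times GL_1$ is the stabilizer of a projector in $\End(V)$, and $G$ is the stabilizer in this group of $v_0\ot1$. This vector lies in a module for the reductive group $GL(V_0)\times GL_1$, and such a module embeds in a $GL(V)$-module.

We can now prove the main result.

\begin{theorem}\label{main}
Let $G$ be an affine algebraic group over an algebraically closed field of characteristic $0$. The assignment $\tau\mapsto F_\tau$ is a bijection from the conjugacy classes of triples $(S,\Phi,r)$ for $G$ to the equivalence classes of indecomposable classical semisimple module categories of finite rank over $\Rep(G)$. The support of $F_\tau$ is $K_\tau$.
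\end{theorem}

\begin{proof}
Let $F$ be such a module category. To show that it comes from a triple, we may assume that it is minimal, by Proposition \ref{support} and Lemma \ref{descend}. Embed $G$ in $GL(V)$ as a stabilizer. By Proposition \ref{exist}, $F\circ\Res\cong F_\tau$ for a triple $\tau$ for $GL(V)$. Its support is $G$, so $F_\tau$ is minimal over $\Rep(K_\tau)$ by Proposition \ref{vectors}. By Proposition \ref{support}, some element of $GL(V)$ conjugates $(K_\tau,F_\tau)$ to $(G,F)$. It takes $\tau$ to a triple for $G$ which gives $F$.

Next let $G$ be arbitrary, and let $\alpha:F_\tau\to F_{\tau'}$ be a monoidal isomorphism, where $\tau,\tau'$ are triples for $G$. Realize $G\subseteq GL(V)$ as the stabilizer of $v\in U$. By Proposition \ref{unique}, the restriction of $\alpha$ to $\Rep(GL(V))$ is standard, with a conjugator $g\in GL(V)$ taking $\tau$ to $\tau'$. Hence $\alpha_U\circ\Phi(v)=\Phi'(gv)$. On the other hand, $v:\one\to U$ is a morphism in $\Rep(G)$, so $\alpha_U\circ\Phi(v)=\Phi'(v)$. Since $\Phi'$ is faithful, $gv=v$, i.e., $g\in G$.

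Finally, choose the support $K$ of $F_\tau$ inside $K_\tau$. By what we have proved, $\tau$ is conjugate to a triple for $K$. So $K$ contains a conjugate of $K_\tau$, and $K=K_\tau$.
\end{proof}

\section{applications and examples}\label{appl}

\subsection{Toral pairs}
Suppose that $T=S^0$ is a torus. Let $\Lambda$ be its character lattice, and put $\pi=S/T$ and $\Pi=\Lambda\rtimes\pi$. Then $\Rep(S)$ is the equivariantization $\Rep(T)^\pi$. The crossed product $\Rep(T)\rtimes\pi$ is the category of $\Pi$-graded vector spaces with an associator $\omega$, which is determined by the extension $S$ and is trivial on $\Lambda$.

Passing to $\pi$-equivariant objects identifies module categories over $\Rep(T)\rtimes\pi$ with those over $\Rep(S)$ (\cite{T}; see also \cite[Section 2]{G3}). As in \cite{O}, the former are the categories $\M(P,\psi)$ with simple objects $\Pi/P$. Here $P\subseteq\Pi$ has finite index, and $\psi$ is a $k^\times$-valued $2$-cochain on $P$ with coboundary $\omega|_P$. The pair is taken up to conjugation and coboundaries.

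The category $\M(P,\psi)^\pi$ is classical, with $d$ the length of the underlying object. It has rank $1$ exactly when $\Pi=\pi P$ and the $2$-cocycle induced on $\pi\cap P$ is nondegenerate. In rank $1$, the following criterion is proved in \cite{G3}.

\begin{proposition}\label{explicit}
The category $\M(P,\psi)^\pi$ is minimal if and only if $\Pi=\Lambda P$ and the bicharacter $\psi\psi_{21}^{-1}$ of $P\cap\Lambda$ has trivial radical.
\end{proposition}

\begin{proof}
The support $K\subseteq S$ is reductive, so $K=S$ if and only if $\OO(S)^K=k$. We have $\OO(S)=\bigoplus_{\chi\in\Lambda}\Ind_T^S\chi$, and $(\Ind_T^S\chi)^K$ is the space of morphisms from $\one$ to $\Ind_T^S\chi$ in the dual category. By Frobenius reciprocity, this is the space of morphisms $\mathrm{id}\to\chi\ot-$ of $\Rep(T)$-module endofunctors of $\M(P,\psi)$. For trivial $\chi$, its dimension is the number of $\Lambda$-orbits on $\Pi/P$. When there is one orbit, the space is nonzero exactly when $\chi$ lies in the radical of $\psi\psi_{21}^{-1}$ on $P\cap\Lambda$.
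\end{proof}

\begin{remark}\label{sharp}
If $G^0$ is solvable, the simple $G$-modules factor through a quotient whose identity component is a torus. By the above, all semisimple module categories of finite rank over $\Rep(G)$ are then classical, so Theorem \ref{main} classifies all of them.

On the other hand, $\Rep(SL_2)$ has fiber functors sending the standard module to a space of any dimension $N\ge3$ \cite{Bi}. These are minimal: proper subgroups of $SL_2$ have solvable identity component, and so carry only classical fiber functors. Thus Theorem \ref{torus} fails without classicality.
\end{remark}

\subsection{Hopf $2$-cocycles}
Since $\Rep(S)$ is semisimple, a dimension preserving fiber functor on it is the forgetful functor with a Hopf $2$-cocycle $\beta$ as tensor structure. So in rank $1$, Theorems \ref{torus} and \ref{main} give the following.

\begin{corollary}\label{cocycles}
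Let $G$ be an affine algebraic group in characteristic $0$.

1) Every Hopf $2$-cocycle for $\OO(G)$ is gauge equivalent to $J(r)\beta$, where $\beta$ is a minimal Hopf $2$-cocycle on a subgroup $S$ with toral identity component, and $r\in(\wedge^2\g)^S$ is a nilpotent $r$-matrix. The subgroup $S$, the gauge class of $\beta$, and $r$ are unique up to simultaneous conjugation.

2) If $G$ is reductive and has a minimal Hopf $2$-cocycle, then $G^0$ is a torus. \qed
\end{corollary}

\begin{example}
Let $G=PGL_2$. By Proposition \ref{explicit}, $S$ cannot have dimension $1$. The only finite subgroups with a nondegenerate cocycle are the trivial group and the Klein four group, and the latter has no invariants in $\wedge^2\g$. The nonzero $r$-matrices form a single orbit, that of $h\wedge e$. So we recover the three gauge classes: the trivial one, the Jordanian one, and the one supported on the Klein group.
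\end{example}

\subsection{Compact groups}
An ergodic action of a compact group $H$ on a von Neumann algebra $\mathcal{B}$ has \emph{full multiplicity} if each irreducible representation $X$ occurs $\dim X$ times. In this case $F(X)=(X\ot\mathcal{B})^H$, with tensor structure given by the product of $\mathcal{B}$, is a dimension preserving unitary fiber functor \cite{W,BDV}.

\begin{corollary}
If a compact group $H$ acts ergodically with full multiplicity on a factor, then $H^0$ is abelian.
\end{corollary}

\begin{proof}
Define $\D(F)$ and $\widetilde F$ as in Section \ref{supp}. An element of $(X\ot\mathcal{B})^H$ is a morphism $\one\to\widetilde F(X)$ exactly when its coefficients commute with all $H$-finite elements of $\mathcal{B}$. These coefficients are then scalars, so by duality $\widetilde F$ is fully faithful. The maps $s_X$ are unitary, so orthogonal complements of subobjects of $\widetilde F(Y)$ are subobjects. Hence $\widetilde F$ takes simple objects to simple objects.

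Suppose that $H^0$ is not abelian. Choose a representation $V$, of dimension $n$, in which $H^0$ has nonabelian image. Then choose an irreducible representation $U$ of the image of $H$ in $GL(V)$ with $\dim U>\mathsf{j}(n)$. Since $F(U)$ is finite dimensional, it is already simple with respect to finitely many of the maps $s_X$. Let $G$ be the complexification of a Lie quotient of $H$ through which $V$ and these $X$ factor, and let $S$ be the support of $F$ restricted to $\Rep(G)$. Then $S$ acts irreducibly on $U$. By unitarity, $S$ acts semisimply on every $G$-module, so it is reductive. By Lemma \ref{descend} and Theorem \ref{torus}, $S^0$ is a torus.

The image of $S$ in $GL(V)$ thus contains an increasing sequence of finite subgroups with Zariski dense union. One of them acts irreducibly on $U$, so $\dim U\le\mathsf{j}(n)$, a contradiction.
\end{proof}

\end{document}
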